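\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cO}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Char}{\mathrm{Char}}
\newcommand{\Irr}{\mathrm{Irr}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}

\title[Representation growth of $\SL_n(\cO)$]{Representation Growth of Compact Special\\ Linear Groups of arbitrary degree}
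\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Compact special linear groups, representation growth, abscissa of convergence, group algebras}
\subjclass[2020]{20C15, 20G25, 22E50, 11M41}

\begin{document}

\begin{abstract}
Let $\cO$ be a compact discrete valuation ring, and let $\alpha$ be the abscissa of convergence of the representation zeta function of $\SL_n(\cO)$. We prove that $1/4\le \alpha\le 1/2+1/n$ if the characteristic of $\cO$ is zero or is large in terms of $n$. The upper bound is attained for $n=2$. For rings of arbitrary characteristic we prove $1/4\le\alpha\le 4/5+14/n^2$. We also show that, once the residual characteristic exceeds a bound depending only on $n$, the complex group algebras of $\GL_n(\cO/\fp^r)$ and $\SL_n(\cO/\fp^r)$ depend on $\cO$ only through its residue field, for every $r$. This proves Onn's conjecture on $\GL_n$ for all but finitely many primes.
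\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Throughout, $F$ is a non-Archimedean local field, $\cO$ is its valuation ring and $\fp=(\pi)$ is the maximal ideal. The residue field $\Fq$ has characteristic $p$, and $\cO_r=\cO/\fp^r$. All representations are complex, continuous and finite-dimensional. The \emph{representation zeta function} of a compact group $H$ is
\[
\zeta_H(s)=\sum_{\rho\in\Irr(H)}\dim(\rho)^{-s}.
\]
Suppose that $H$ is infinite and that the number $R_N(H)$ of its irreducible representations of dimension at most $N$ is always finite. Then the \emph{abscissa of convergence} of $\zeta_H$ is $\alpha(H)=\limsup_N \log R_N(H)/\log N$. This article is about $\alpha(\SL_n(\cO))$.

In degree two the answer is $\alpha(\SL_2(\cO))=1$ for every $\cO$. This is due to Jaikin-Zapirain~\cite{Jai} for odd $p$, to Avni--Klopsch--Onn--Voll~\cite{AKOV12} in characteristic zero, and to Hassain--Singla~\cite{HS} in characteristic two, following work of H\"as\"a--Stasinski~\cite{HaSt}. One has $\alpha(\SL_3(\cO))=2/3$ for $p>3$ (see \cite{AKOV13,AKOV16} and Onn--Prasad--Singla~\cite{OPS}), and $\alpha(\SL_4(\cO))=1/2$ for $\Char(\cO)=0$ and odd $p$ (Zordan~\cite{Zor}). For general $n$, Larsen--Lubotzky proved the lower bounds $2/n$ and $1/15$, the second as part of a result on all isotropic groups \cite[Proposition~6.6, Theorem~8.1]{LL}. In characteristic zero, Aizenbud--Avni~\cite{AA} obtained the upper bound $22$, and Budur~\cite{Bud} showed that $\alpha(\SL_n(\cO))<2$. Both proofs go through rational singularities of representation varieties. We are not aware of an earlier upper bound, independent of $n$, in a fixed positive characteristic. Our main result is the following.

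\begin{thm}\label{thm:main}
Let $n\ge2$, and let $p_0(n)$ be the constant of Theorem~\ref{thm:algebras}.
\begin{enumerate}
\item For every $\cO$, we have $\displaystyle \alpha(\SL_n(\cO))\ge \frac{\lfloor n^2/4\rfloor}{n^2-1}\ge\frac14$.
\item If $\Char(\cO)=0$ or $p>p_0(n)$, then $\displaystyle \alpha(\SL_n(\cO))\le \frac12+\frac1n$.
\item Let $n\ge3$. For every $\cO$, we have $\displaystyle \alpha(\SL_n(\cO))\le \frac45+\frac{14}{n^2}$. If $\Char(\cO)\nmid n$, then $\alpha(\SL_n(\cO))\le 4/5$. If $\Char(\cO)\ne3$, then $\alpha(\SL_3(\cO))=2/3$.
\end{enumerate}
\end{thm}

Hence the value $1$ found for $\SL_2$ is the maximum over all degrees and all rings, and is attained only in degree two, with the possible exception of the cases $3\le n\le8$, $\Char(\cO)\mid n$. Part (1) also shows that the formula $\alpha=2/n$ fails for every $n\ge8$. The proof is in Section~\ref{sec:growth}.

The positive characteristic case of (2) comes from an exact comparison of rings. Onn~\cite{Onn} conjectured that $\mathbb C[\GL_n(\cO_r)]$ depends on $\cO$ only through $q$. This is known for $n=2$ \cite{Onn}, for $r=2$ (Singla~\cite{Sin}), and for $n=3$, $p>3$ \cite{OPS}. Hadas~\cite{Had} compared $\Fq[t]/(t^r)$ with the Witt ring $W_r(\Fq)$ for any smooth linear group scheme, when $p$ exceeds a bound depending on the group and on $r$. For the linear groups we remove the dependence on $r$, which is what is needed to pass to the compact groups.

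\begin{thm}\label{thm:algebras}
For each $n\ge 2$ there is $p_0(n)$ with the following property. If $\cO$ and $\cO'$ have isomorphic residue fields of characteristic $p>p_0(n)$, then for every $r\ge1$,
\[
\mathbb C[\GL_n(\cO_r)]\cong\mathbb C[\GL_n(\cO'_r)]\quad\text{and}\quad \mathbb C[\SL_n(\cO_r)]\cong\mathbb C[\SL_n(\cO'_r)].
\]
\end{thm}

See Section~\ref{sec:algebras} for its proof. Some restriction on $p$ is necessary, since the second isomorphism fails for $n=p=2$ \cite{HS}. Together with the rationality theorem of \cite{Jai} for $\SL_n(W(\Fq))$, the theorem gives the next result. It answers the question of rationality in positive characteristic \cite[Problem~6.2]{LL} for $\SL_n$ and large $p$.

\begin{corollary}\label{cor:rational}
For $p>p_0(n)$, the groups $\SL_n(\Fq[[t]])$ and $\SL_n(W(\Fq))$ have the same representation zeta function. It is a finite sum $\sum_i n_i^{-s}f_i(p^{-s})$, with positive integers $n_i$ and rational functions $f_i$.
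\end{corollary}

We do not determine $\alpha(\SL_n(\cO))$ for $n\ge5$, and we do not know whether Theorem~\ref{thm:main}(2) holds in all characteristics. It seems plausible that the abscissa tends to $1/4$ as $n\to\infty$.

\section{Basic framework and outline of the proofs}\label{sec:framework}

Put $\Lambda=M_n(\cO)$, $G=\GL_n(\cO)$ and $\fg=M_n(\Fq)$. For $i\ge1$ let $M^i=I+\pi^i\Lambda$ and $K^i=M^i\cap\SL_n(\cO)$. We identify $M^i/M^{i+1}$ with $\fg$ by $I+\pi^ix\mapsto\bar x$. The abscissa is unchanged on passing to a subgroup of finite index \cite[\S4]{LL}, so $\alpha(\SL_n(\cO))=\alpha(K^i)$. Fix a character $\psi$ of $F$ that is trivial on $\cO$ but not on $\pi^{-1}\cO$, and put $\bar\psi(\bar x)=\psi(x/\pi)$ for $x\in\cO$. We normalize $|\pi|=q^{-1}$, write $[u,v]=uvu^{-1}v^{-1}$ in groups, and denote Haar averages by $\E$. Implied constants may depend on $n$, $\cO$ and $s$.

In characteristic zero we use the orbit method. For $X\in M_n(F)$ let
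\[
C(X)=\{Y\in\Lambda\mid [X,Y]\in\Lambda\},\qquad D(X)=[\Lambda:C(X)]^{1/2}.
\]
Up to a bounded factor, $D(X)$ is the dimension of the representation attached to $X$. A finite extension of $F$ reduces the problem to the space $\mathfrak b$ of upper triangular matrices of trace zero. There we have the following estimate, proved in Section~\ref{sec:triangular}.

\begin{proposition}\label{prop:triangular}
Let $\Char(F)=0$. For $T\ge1$, the set $\{X\in\mathfrak b\mid D(X)\le q^T\}$ has measure $O(T^{n^2}q^{(3/2+1/n)T})$.
\end{proposition}

In positive characteristic we replace the orbit method by averages of characters over the word
\[
W(x,y)=(I+xy)(I+yx)^{-1}.
\]
It has the same distribution as a commutator (Lemma~\ref{lem:commutator}). Unlike a commutator, it satisfies $W(\pi x,y)=W(x,\pi y)$, and this relates different layers of the congruence filtration.

Let $\rho\in\Irr(M^1)$ and $\tau=\tr\rho/\dim\rho$. For $m\ge1$, let $\Theta_m$ be the set of irreducible constituents of $\rho|_{M^m}$, a single $M^1$-orbit. Put $d_m=\sum_{\theta\in\Theta_m}\dim(\theta)^2$. This is the dimension of the span of $\rho(M^m)$, so $\dim(\rho)^2=d_1\ge d_2\ge\cdots$. The $m$-th \emph{shadow} of $\rho$ is
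\[
\fs_m=\text{the image of }\{u\in M^m\mid\tau(u)\ne0\}\text{ in }M^m/M^{m+1}=\fg.
\]
The name is borrowed from \cite{AKOV16}, where shadows are reductions modulo $\fp$ of centralizers of matrices. For $m\ge2$ and $A,B\in\fg$, define
\[
\phi_m(A,B)=\E_{x,y\in\Lambda,\ \bar x=A,\ \bar y=B}\ \tau(W(\pi^mx,y)),\qquad w_m=\E_{A,B}\ \phi_m(A,B).
\]
Both $\fs_m$ and $\phi_m$ depend only on $\tau|_{M^m}$, hence only on $\Theta_m$.

\begin{thm}\label{thm:shadows}
The following hold for every $\cO$, every $\rho\in\Irr(M^1)$ and every $m\ge2$.
\begin{enumerate}
\item The set $\fs_m$ is an $\Fq$-subspace of $\fg$, and $\Fq[A]\subseteq\fs_m$ for all $A\in\fs_m$.
\item We have $w_{m+1}=1/d_m$ and $d_m/d_{m+1}=[\fg:\fs_m]$.
\item There is an alternating $\Fq$-bilinear form $\beta_m$ on $\fs_m$ such that $\phi_m=d_{m+1}^{-1}\,\bar\psi\circ\beta_m$ on $\fs_m\times\fs_m$, and $\phi_m=0$ elsewhere. The radical of $\beta_m$ is $\fs_{m-1}$.
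\end{enumerate}
\end{thm}

We write $c_m$ for the codimension of $\fs_m$ in $\fg$, and call $(c_m)_{m\ge2}$ the \emph{profile} of $\rho$. By the theorem, it is a non-increasing sequence of even integers in $[0,n^2]$ that is eventually zero, and
\begin{equation}\label{eq:profile}
w_{m+1}^{-1}=d_m=q^{c_m+c_{m+1}+\cdots}\qquad(m\ge2).
\end{equation}
Thus the shadow changes at most $n^2$ times, however large the level of $\rho$. This is why $p_0(n)$ is independent of $r$. At a step where the shadow does not change, the number of choices is bounded by the size of its abelianization, which we control as follows.

\begin{proposition}\label{prop:lie}
Let $\fs$ be a Lie subalgebra of codimension $c$ in $\mathfrak{gl}_n$ over any field, and let $h=\dim(\fs/[\fs,\fs])-1$. Then either $5h\le2c$, or $n\le4$ and $h\le n-1$.
\end{proposition}

The proofs of Theorem~\ref{thm:shadows} and Proposition~\ref{prop:lie} are postponed to Sections~\ref{sec:shadows} and~\ref{sec:lie}. They use nothing from Sections~\ref{sec:triangular}--\ref{sec:algebras}.

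We record one identity for later use. If $z$ commutes with $x$ and $y'=y+(I+yx)z$, then $I+xy'=(I+xy)(I+xz)$ and $I+y'x=(I+yx)(I+xz)$. For $x$ in the radical of the ring, the map $y\mapsto y'=y(I+xz)+z$ is a measure-preserving bijection, and
\begin{equation}\label{eq:shift}
W\bigl(x,\,y+(I+yx)z\bigr)=W(x,y).
\end{equation}

\section{Orbits of triangular matrices}\label{sec:triangular}

In this section we prove Proposition~\ref{prop:triangular}. For $Z\in M_N(F)$, let $q^{\kappa_i(Z)}$ be the largest absolute value of a minor of $Z$ of size at most $i$, where the empty minor is $1$. It depends only on $Z$ modulo $M_N(\cO)$. Put $k_i(Z)=\kappa_i(Z)-\kappa_{i-1}(Z)$. If $Z$ has Smith form $\mathrm{diag}(z_1,\dots,z_N)$ with $|z_1|\ge\cdots\ge|z_N|$, then $q^{k_i(Z)}=\max(1,|z_i|)$. So $\kappa(Z):=\kappa_N(Z)$ is the length of the image of $Z\colon\cO^N\to(F/\cO)^N$. In particular,
\begin{equation}\label{eq:minors}
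D(X)^2=q^{\kappa(\ad X)}.
\end{equation}

\begin{lemma}\label{lem:D}
Let $X\in M_n(F)$.
\begin{enumerate}
\item We have $\log_qD(X)\ge\sum_{i}(n+1-2i)\,k_i(X)$.
\item If $X$ is upper triangular, then $2\log_qD(X)\ge\sum_j\kappa(X-X_{jj}I)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The pairing $(Y,Z)\mapsto\psi(\tr(X[Y,Z]))$ is non-degenerate on $\Lambda/C(X)$, a group of order $D(X)^2$. The left ideal $\mathfrak r=\{Y\in\Lambda\mid YX\in\Lambda\}$ is isotropic, because $\tr(X[Y,Z])=\tr((ZX)Y)-\tr((YX)Z)$. Hence $[\mathfrak r:\mathfrak r\cap C(X)]\le D(X)$.

Now $\mathfrak r\cap C(X)=\{Y\in\mathfrak r\mid XY\in\Lambda\}$. Write $X=g\Delta g'$ with $g,g'\in G$ and $\Delta$ in Smith form, and put $Y'=g'Yg$. Then $\mathfrak r$ is defined by $\val(Y'_{ij})\ge k_j$, and $\mathfrak r\cap C(X)$ by $\val(Y'_{ij})\ge\max(k_i,k_j)$. The logarithm of the index is therefore $\sum_{i<j}(k_i-k_j)=\sum_i(n+1-2i)k_i$.

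(2) If $Y$ has columns $y_1,\dots,y_n$, then the $j$-th column of $[X,Y]$ is $(X-X_{jj}I)y_j-\sum_{i<j}X_{ij}y_i$. So $\ad X$ is block triangular, with diagonal blocks $X-X_{jj}I$. A product of minors of the diagonal blocks is a minor of $\ad X$, and \eqref{eq:minors} gives the claim.
\end{proof}

\begin{lemma}\label{lem:count}
Modulo integral matrices, there are at most $(T+1)^{n^2}q^T$ upper triangular $X\in M_n(F)$ with $\sum_{i=1}^n\kappa_i(X)\le T$.
\end{lemma}

\begin{proof}
Let $X_m$ be the upper left $m\times m$ corner of $X$. The integers $\kappa_i(X_m)$, $1\le i\le m\le n$, lie in $[0,T]$. Fix them, in one of at most $(T+1)^{n^2}$ ways, and put $S_m=\sum_{i=1}^m\kappa_i(X_m)$ and $S_0=0$.

Given $X_{m-1}$, we count the possible last columns $y$ of $X_m$. After integral operations on the first $m-1$ rows and columns, $X_{m-1}=\mathrm{diag}(z_1,\dots,z_{m-1})$ is in Smith form. For $i\le m$ let $J=\{l<i\mid |z_l|>1\}$. The minor of $X_m$ with rows $J\cup\{i\}$ and columns $J\cup\{m\}$ has absolute value $|y_i|\,q^{\kappa_{i-1}(X_{m-1})}$. Hence
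\[
|y_i|\le q^{\kappa_i(X_m)-\kappa_{i-1}(X_{m-1})},
\]
and the exponent is non-negative. So there are at most $q^{S_m-S_{m-1}}$ columns $y$ modulo $\cO^m$. The product over $m$ is $q^{S_n}\le q^T$.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{prop:triangular}]
Let $X\in\mathfrak b$ with $D(X)\le q^T$. By Lemma~\ref{lem:D}(2), there is $j$ such that $X'=X-X_{jj}I$ satisfies $\kappa(X')\le2T/n$. Since $D(X')=D(X)$, Lemma~\ref{lem:D}(1) gives
\[
\sum_i\kappa_i(X')=\frac12\sum_i(n+1-2i)k_i(X')+\frac{n+1}2\,\kappa(X')\le\Bigl(\frac32+\frac1n\Bigr)T.
\]
For each $j$, the map $X\mapsto X'$ is a linear isomorphism from $\mathfrak b$ onto the space of upper triangular matrices with $(j,j)$ entry zero. The result follows from Lemma~\ref{lem:count}.
\end{proof}

\section{Representation growth of $\SL_n(\cO)$}\label{sec:growth}

In this section we prove the three parts of Theorem~\ref{thm:main} in order.

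\subsection{The lower bound}
We induce from a congruence subgroup attached to a distant vertex of the building. That such vertices should raise the growth rate is the idea behind \cite[\S\S8, 11]{LL}.

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}(1)]
Let $a=\lceil n/2\rceil$, $b=\lfloor n/2\rfloor$ and $k\ge1$, and write matrices in blocks of sizes $a,b$. Put
\[
g=\mathrm{diag}(I_a,\pi^kI_b),\qquad H=gM^kg^{-1},\qquad H'=gM^{2k}g^{-1},\qquad P=G\cap gGg^{-1}.
\]
Then $M^{2k}\subseteq H\trianglelefteq P$, and $P$ is the stabilizer in $G$ of $\cO_k^a\oplus0\subseteq\cO_k^n$. Let $Z$ be the centre of $G$. Since $H$ and $M^k$ have the same Haar measure,
\[
[G:ZH]=|\GL_n(\cO_k)|/|\cO_k^\times|\le q^{k(n^2-1)},\qquad [G:P]\ge q^{kab}.
\]
The characters of $H/H'$ are $\theta_X(I+\pi^kgYg^{-1})=\psi(\pi^{-k}\tr(XY))$, for $X\in M_n(\cO_k)$. Call $X$ \emph{good} if its upper right block $X_{12}$ has rank $b$ modulo $\fp$. There are at least $q^{kn^2}/4$ good matrices. For each of them choose $\rho_X\in\Irr(G)$ containing $\theta_X$. It contains a linear character of $ZH$, so $\dim\rho_X\le q^{k(n^2-1)}$.

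We claim that if $X,X'$ are good and $\theta_X,\theta_{X'}$ occur in the same $\rho\in\Irr(G)$, then they are $P$-conjugate. On $M^{2k}$ we have
\[
\theta_X(I+\pi^{2k}Y)=\psi(\pi^{-k}\tr(N_XY)),\qquad N_X=\begin{bmatrix}0&X_{12}\\0&0\end{bmatrix}\in M_n(\cO_k).
\]
By Clifford theory, $N_X$ and $N_{X'}$ are $G$-conjugate. Both have kernel $\cO_k^a\oplus0$, so every conjugating element lies in $P$. We may thus assume that $\theta_X$ and $\theta_{X'}$ have the same restriction $\eta$ to $M^{2k}$. The inertia group of $\eta$ lies between $H$ and $P$, so it contains $H$ as a normal subgroup. It acts irreducibly on the $\eta$-isotypic part of $\rho$, where both $\theta_X$ and $\theta_{X'}$ occur. A second application of Clifford theory proves the claim.

Suppose now that $\rho_X\cong\rho_{X'}\otimes(\lambda\circ\det)$ for a character $\lambda$ of $\cO^\times$. Then $\rho_X|_{H'}$ contains both $1$ and $\lambda\circ\det$. By Mackey's formula, $\lambda\circ\det$ is trivial on $H'\cap hH'h^{-1}$ for some $h\in G$. In a basis adapted to both lattices $g\cO^n$ and $hg\cO^n$, this intersection contains all diagonal matrices with entries in $1+\fp^{2k}$. So $\lambda$ is trivial on $1+\fp^{2k}$, and $\lambda\circ\det$ restricts to $\theta_{cI}$ on $H$ for some $c\in\cO_k$. By the claim, $\theta_{X'+cI}$ is $P$-conjugate to $\theta_X$. For given $X$, this leaves at most $q^k[P:ZH]\le q^{k(n^2-ab)}$ possibilities for $X'$.

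The $\rho_X$ therefore represent at least $q^{kab}/4$ twist classes. Representations in different twist classes have disjoint restrictions to $\SL_n(\cO)$. Hence $R_N(\SL_n(\cO))\ge q^{kab}/4$ for $N=q^{k(n^2-1)}$, and we let $k\to\infty$.
\end{proof}

\subsection{The upper bound in characteristic zero and for large $p$}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}(2)]
By Corollary~\ref{cor:rational}, whose proof does not use this section, we may assume $\Char(F)=0$. Fix $s>1/2+1/n$. For large $m$, the orbit method applies to $K^m$ and its Lie lattice $\mathfrak l=\pi^m\fsl_n(\cO)$, for every $p$. It gives
\[
\zeta_{K^m}(s)=\sum_{\omega\in\widehat{\mathfrak l}}[\mathfrak l:\mathrm{Rad}(\omega)]^{-1-s/2},
\]
where $\mathrm{Rad}(\omega)$ is the radical of $(Y,Z)\mapsto\omega([Y,Z])$; see \cite[\S2]{Jai} and \cite{AKOV13}. The characters $\omega$ are the maps $\psi(\tr(X\,\cdot))$, with $X\in\fsl_n(F)$ taken modulo a lattice, and $[\mathfrak l:\mathrm{Rad}(\omega)]\asymp D(X)^2$. So we must show that
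\begin{equation}\label{eq:integral}
\int_{\fsl_n(F)}D(X)^{-2-s}\,dX<\infty.
\end{equation}

Consider first the \emph{split locus}, where all eigenvalues of $X$ lie in $F$. The function $D$ is $G$-invariant. By Weyl's integration formula and the Iwasawa decomposition, the integral over the split locus is a constant multiple of
\[
\int_{\mathfrak b}D(X)^{-2-s}\prod_{i<j}|X_{ii}-X_{jj}|\,dX.
\]
Up to sign, $\prod_{i<j}(X_{ii}-X_{jj})^2$ is a coefficient of the characteristic polynomial of $\ad X$. By \eqref{eq:minors}, the integrand is at most $D(X)^{-1-s}$. Since $1+s>3/2+1/n$, the integral converges by Proposition~\ref{prop:triangular}. The same holds over every finite extension $F'$ of $F$.

We now pass to the whole space. Choose a smooth projective birational model $\mathbf Y$ of $\fsl_n$ over $F$ with two properties. First, the fractional ideal generated by the minors $f$ of $\ad X$, including $1$, is invertible. Second, its divisor and that of $dX$ are supported on a simple normal crossings divisor. For a component $E$ of the latter, put
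\[
\mu(E)=1+\ord_E(dX)-(1+s/2)\min_f\ord_E(f).
\]
In local coordinates on the compact manifold $\mathbf Y(F)$, the density in \eqref{eq:integral} is $\asymp\prod_E|y_E|^{\mu(E)-1}$, where $y_E$ is a local equation of $E$. It thus suffices to show that every $\mu(E)$ is positive.

Let $\widetilde{\mathbf Y}$ be the normalization of $\mathbf Y$ in the splitting field of the generic characteristic polynomial. Let $\widetilde E$ be a prime divisor above $E$, with ramification index $e$. In characteristic zero, $1+\ord_{\widetilde E}(dX)=e(1+\ord_E(dX))$, so $\mu(\widetilde E)=e\mu(E)$. Take a general closed point of $\widetilde E$, with residue field $F'$. Near the corresponding smooth point of $\widetilde{\mathbf Y}(F')$, the pulled back density is $\asymp|y|^{e\mu(E)-1}$ for a local coordinate $y$. Outside a null set, $\widetilde{\mathbf Y}(F')$ maps into the split locus of $\fsl_n(F')$ with fibres of size at most $n!$. So this density is integrable, and $\mu(E)>0$.
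\end{proof}

\subsection{The upper bound in arbitrary characteristic}
Let $n\ge3$. Let $\mathcal R_k$ be the set of $\rho\in\Irr(M^1)$ that are trivial on $M^{k+1}$ and non-trivial on $K^k$. On $M^k$, such a $\rho$ is a multiple of a character $A\mapsto\bar\psi(\tr(XA))$ with $X\in\fg$ non-scalar. If $k\ge3$, then $\fs_k=\fg$ and $\beta_k(A,B)=\tr(X[A,B])$, so $\fs_{k-1}$ is the centralizer of $X$.

Call an index $m$ with $3\le m<k$ \emph{stable} if $c_{m-1}=c_m$, that is, if $\beta_m=0$. All but $O(1)$ of the indices $m\le k$ are stable. For $m\ge2$, put $\epsilon_m=1$ if $\fs_m\subseteq\fsl_n(\Fq)$, and $\epsilon_m=0$ otherwise. Put $\gamma=1/3$ if $n=3$, and $\gamma=2/5$ if $n\ge4$. The next lemma is an analogue for representations of the count of shadow-preserving lifts of matrices in \cite{AKOV16,Zor}.

\begin{lemma}\label{lem:stable}
Let $m$ be stable for $\rho\in\mathcal R_k$.
\begin{enumerate}
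\item At most $q^{1+\gamma c_m}$ of the $M^1$-orbits in $\Irr(M^m)$ above $\Theta_{m+1}$ have $\beta_m=0$.
\item If $\epsilon_m=1$, then $c_m\ge\frac5{12}(n^2-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\fs=\fs_m$ and $c=c_m$. Since $M^m/M^{m+1}$ is central in $M^1/M^{m+1}$, the orbits above $\Theta_{m+1}$ are the twists of $\Theta_m$ by the characters $\bar\psi\circ\xi$, $\xi\in\fg^*$. Twisting multiplies $\tau|_{M^m}$ by $\bar\psi\circ\xi$. So it preserves $\fs$, and two functionals give the same orbit exactly when they agree on $\fs$.

As $W(\pi^mx,y)\equiv I+\pi^m[x,y]$ modulo $\pi^{m+1}$, twisting adds $\xi([A,B])$ to $\beta_m(A,B)$. In particular, every $\xi$ that vanishes on $\fs$ vanishes on $[\fs,\fs]$, so $\fs$ is a Lie subalgebra. The number of orbits with $\beta_m=0$ is then $q^{1+h}$, where $h=\dim(\fs/[\fs,\fs])-1$.

It remains to see that $h\le\gamma c$. For $n\ge5$ this is Proposition~\ref{prop:lie}. Let $n\in\{3,4\}$. Since $\fs$ lies in the centralizer of the non-scalar matrix $X$, we have $c\ge2n-2$. If equality holds, then $\fs$ is the centralizer of a matrix of rank one, and $h=1$. Otherwise $c\ge2n$, because $c$ is even. For $n=3$ this gives $h\le2\le c/3$. For $n=4$ it gives $3\le2c/5$, and Proposition~\ref{prop:lie} applies. This proves (1).

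For (2), Theorem~\ref{thm:shadows}(1) shows that $\tr(A^2)=\tr(A^3)=0$ for all $A\in\fs$. Polarize the first identity if $p$ is odd, and the second if $p=2$. In both cases $\tr(A[B,C])=0$ for all $A,B,C\in\fs$. Hence $\dim[\fs,\fs]\le c$, and $n^2-c\le c+h+1\le\frac75c+1$.
\end{proof}

Let $t(\rho)$ be the number of characters $\lambda$ of $1+\fp$ with $\rho\otimes(\lambda\circ\det)\cong\rho$. Put $\delta=1-1/n$ if $\Char(\cO)\mid n$, and $\delta=0$ otherwise.

\begin{lemma}\label{lem:twists}
For $\rho\in\mathcal R_k$, we have $t(\rho)=O(q^{\delta\sum_m\epsilon_m})$.
\end{lemma}

\begin{proof}
Restriction to scalar matrices shows that each such $\lambda$ satisfies $\lambda^n=1$. If $\Char(\cO)\nmid n$, only finitely many characters do so. Assume $\Char(\cO)\mid n$, and let $p^a$ be the $p$-part of $n$, so that $\lambda^{p^a}=1$.

Say that $\lambda$ has level $m$ if it is trivial on $1+\fp^{m+1}$ but not on $1+\fp^m$. Then $n\nmid m$, because $(1+x\pi^{l})^{p^a}=1+x^{p^a}\pi^{lp^a}$. Also $\lambda\circ\det$ is trivial on the support of $\tau$, so $\epsilon_m=1$ if $m\ge2$. The shadows are nested, so the indices with $\epsilon_m=1$ form an interval. Hence at most $\delta\sum_m\epsilon_m+2$ levels occur. Each contributes a factor at most $q$ to the order $t(\rho)$ of the group of these characters.
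\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}(3)]
A non-trivial $\sigma\in\Irr(K^1)$ lies under some $\rho\in\mathcal R_k$ for a unique $k$, and then under exactly $q^k/t(\rho)$ members of $\mathcal R_k$. Since $\langle\rho|_{K^1},\rho|_{K^1}\rangle=t(\rho)$, the restriction $\rho|_{K^1}$ is a sum of at most $t(\rho)$ irreducible representations of equal dimension. So for $s>0$,
\begin{equation}\label{eq:SLGL}
\zeta_{K^1}(s)\le1+\sum_{k\ge1}q^{-k}\sum_{\rho\in\mathcal R_k}t(\rho)^{2+s}\dim(\rho)^{-s}.
\end{equation}

Fix $k$ and the monotone sequences $(c_m)$ and $(\epsilon_m)$. There are $k^{O(1)}$ choices for these. Build $\rho$ by choosing $\Theta_k,\Theta_{k-1},\dots,\Theta_1$ in turn. Each step allows at most $q^{n^2}$ choices, and a stable step at most $q^{1+\gamma c_m}$. Moreover $\dim(\rho)^2\ge d_2=q^{\sum c_m}$. With Lemma~\ref{lem:twists}, the contribution of these $\rho$ to \eqref{eq:SLGL} is
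\[
O\Bigl(\prod_{m\text{ stable}}q^{\gamma c_m+(2+s)\delta\epsilon_m-sc_m/2}\Bigr).
\]
There are $k-O(1)$ factors, and the exponents range over a finite set. So \eqref{eq:SLGL} converges if all exponents are negative, that is, if
\[
s>\frac{2\gamma c_m+4\delta\epsilon_m}{c_m-2\delta\epsilon_m}\quad\text{at every stable index.}
\]

If $\delta\epsilon_m=0$, the right side is $2\gamma$. This gives the bounds $4/5$ and $2/3$, and $\alpha(\SL_3(\cO))\ge2/3$ holds by \cite[Proposition~6.6]{LL}. Otherwise the right side is at most
\[
\frac45+\frac{28}{5(c_m/\delta-2)},
\]
and it suffices to check that $c_m/\delta\ge\frac25n^2+2$. Lemma~\ref{lem:stable}(2) gives $c_m/\delta\ge\frac5{12}n(n+1)$, which is enough for $n\ge5$. For $n=3$ and $n=4$ it gives $c_m\ge4$ and $c_m\ge7$ respectively, which is again enough.
\end{proof}

\section{Group algebras of $\GL_n(\cO_r)$ and $\SL_n(\cO_r)$}\label{sec:algebras}

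This section contains the proof of Theorem~\ref{thm:algebras}. Like Hadas~\cite{Had}, we recover character degrees from finitely many Frobenius-type counts, to which a transfer principle applies. Here the numbers $w_m$ first isolate a single profile, so that the length of the words involved is bounded independently of $r$. We use the transfer principle in the following form.

\begin{thm}[{see \cite{Den} and \cite[\S9]{CL}}]\label{thm:transfer}
For a finite set $\mathcal F\subseteq\mathbb Z[x_1,\dots,x_N]$ there is $p(\mathcal F)$ with the following property. For $p>p(\mathcal F)$ and all integers $(m_f)_{f\in\mathcal F}$, the measure of $\{x\in\cO^N\mid\val f(x)\ge m_f\text{ for all }f\in\mathcal F\}$ depends on $\cO$ only through $q$.
\end{thm}

The bound $p(\mathcal F)$ does not depend on the $m_f$: it comes from a single resolution of $\prod_f f$ over $\mathbb Q$, which has good reduction at all large primes.

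\begin{lemma}\label{lem:degrees}
There is $N=N(n)$ such that, for $\cO=\Fq[[t]]$ with $p>2n$ and for any $r$, the character degrees of $\GL_n(\cO_r)$ and $\SL_n(\cO_r)$ lie in at most $N$ cosets of $q^{\mathbb Z}$ in $\mathbb Q^\times$.
\end{lemma}

\begin{proof}
The scalars and $\SL_n(\cO_r)$ generate a normal subgroup of index at most $n$ in $\GL_n(\cO_r)$. So it suffices to treat $\GL_n(\cO_r)$.

Let $R$ be a unital $\Fq$-subalgebra of $M_n(\cO_r)$ containing $\pi M_n(\cO_r)$, with radical $J$. Let $\theta$ be an irreducible character of $1+J$, and let $S\subseteq(R/J)^\times$ be its stabilizer. We claim that $S$ is the unit group of a subalgebra. For a coset $B\in R/J$, put
\[
\Psi(B)=\E_{x\in J,\ y\in B}\ \theta(W(x,y)).
\]
If $y$ is invertible, then $W(x,y)=[v,y]$, where $v=1+xy$ runs through $1+J$. So for invertible $B$ we have $\Psi(B)=\langle\theta,\theta^B\rangle/\theta(1)$, which is non-zero exactly when $B\in S$. By \eqref{eq:shift}, $\Psi(B+c)=\Psi(B)$ for $c\in\Fq$. For each $B$, at most $n$ of the elements $B+c$ fail to be invertible. Hence the support $\mathfrak a$ of $\Psi$ equals $S+\Fq$, and its invertible elements are those of $S$.

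Let $A,B\in\mathfrak a$. As $q>2n$, we can add scalars to $A$ and $B$ so that $A$, $B$ and $A+B$ are all invertible. Then $1+A^{-1}B\in S$, so $A+B\in S$. Thus $\mathfrak a$ is closed under addition. Since $S$ is a group containing $\Fq^\times$, it follows that $\mathfrak a$ is a subalgebra with $\mathfrak a^\times=S$, as claimed.

Apply the Clifford correspondence repeatedly, starting with $R=M_n(\cO_r)$. By the claim, each $\chi\in\Irr(\GL_n(\cO_r))$ is induced from an irreducible character of some $R^\times$ that lies above an $R^\times$-invariant $\theta\in\Irr(1+J)$. The group $L=(R/J)^\times$ is a product $\prod_i\GL_{n_i}(\mathbb F_{q^{f_i}})$ with $\sum_in_if_i\le n$.

Since $1+J$ is a $p$-group, the obstruction in $H^2(L,\mathbb C^\times)$ to extending $\theta$ has $p$-power order \cite[Chapters 8, 11]{Isa}. The subgroup $\prod_i\SL_{n_i}(\mathbb F_{q^{f_i}})$ has index prime to $p$, and its Schur multiplier is trivial because $p\ge5$ \cite{Ste}. So $\theta$ extends to $R^\times$. By Gallagher's theorem,
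\[
\chi(1)=[\GL_n(\cO_r):R^\times]\ \theta(1)\ e
\]
for a character degree $e$ of $L$. The index lies in $q^{\mathbb Z}\,|\GL_n(\Fq)|/|L|$, and $\theta(1)$ is a power of $q$ by Isaacs~\cite{Isa95}. The number of groups $L$ is bounded in terms of $n$. By Green's formula~\cite{Gre}, so is the number of their character degrees.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:algebras}]
Let $p>2n$, and let $\Gamma$ be $\GL_n(\cO_r)$ or $\SL_n(\cO_r)$. For $m\ge3$, let $\mu_m$ be the distribution in $\Gamma$ of $W(\pi^mx,y)$ for random $x,y\in\Lambda$; note that $\det W=1$. Let $\mu_0$ be the distribution of $[u,v]$ for random $u,v\in\Gamma$. These measures are invariant under conjugation. So $\mu_m$ acts on $\chi\in\Irr(\Gamma)$ by a scalar $w_m(\chi)$, and $w_0(\chi)=\chi(1)^{-2}$.

Choose a constituent $\rho$ of $\chi|_{M^1}$. For $\SL_n$, choose a constituent of $\chi|_{K^1}$ and extend it to $M^1=(1+\fp)\times K^1$. For $m\ge3$, the scalar $w_m(\chi)$ is the number $w_m$ attached to $\rho$ in Section~\ref{sec:framework}. By \eqref{eq:profile}, $\chi$ thus has a well-defined profile, and $w_{m+2}(\chi)=q^{c_m(\chi)}w_{m+1}(\chi)$ for $m\ge2$.

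\smallskip\noindent\emph{Step 1: moments.} Taking traces in the regular representation gives
\begin{equation}\label{eq:moments}
\sum_{\chi\in\Irr(\Gamma)}\chi(1)^2\,w_{m_1}(\chi)\cdots w_{m_g}(\chi)=|\Gamma|\,(\mu_{m_1}*\cdots*\mu_{m_g})(\{I\}).
\end{equation}
The probability on the right is a ratio of measures of subsets of $\Lambda^{2g}$. These are cut out by the conditions $x_i\equiv0\bmod\pi^{m_i}$, by conditions that certain determinants are units or are $\equiv1\bmod\pi^r$, and by the condition that the product is $\equiv I\bmod\pi^r$. After inverses are replaced by adjugates, these are Boolean combinations of conditions $\val f\ge m_f$. The polynomials $f$ lie in a finite set depending only on $n$ and $g$. By Theorem~\ref{thm:transfer}, once $p$ is large in terms of $n$ and $g$, the sum \eqref{eq:moments} depends on $\cO$ only through $q$, for all $r,m_1,\dots,m_g$.

\smallskip\noindent\emph{Step 2: isolating a profile.} Let $\mathbf c=(c_m)_{m\ge2}$ be a non-increasing sequence of integers in $[0,n^2]$ that is eventually zero. Let $\mathcal E$ consist of the first and last indices of its maximal constant runs, so that $|\mathcal E|\le2n^2+1$. A profile that agrees with $\mathbf c$ on $\mathcal E$ equals $\mathbf c$. Hence
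\[
Q(\chi)=\prod_{m\in\mathcal E}\ \prod_{0\le c\le n^2,\ c\ne c_m}\bigl(w_{m+2}(\chi)-q^{c}\,w_{m+1}(\chi)\bigr)
\]
vanishes unless $\chi$ has profile $\mathbf c$. In that case, by \eqref{eq:profile}, it is a non-zero number depending only on $\mathbf c$ and $q$. Let $\nu_\cO$ be the measure on $\mathbb R$ to which each $\chi$ of profile $\mathbf c$ contributes the mass $\chi(1)^2$ at the point $\chi(1)^{-2}$. Expand $\sum_\chi\chi(1)^2Q(\chi)w_0(\chi)^j$. This expresses the $j$-th moment of $\nu_\cO$ through sums \eqref{eq:moments} with $g\le n^2(2n^2+1)+j$, with coefficients depending only on $\mathbf c$ and $q$.

\smallskip\noindent\emph{Step 3: conclusion.} We may take $\cO'=\Fq[[t]]$. The profile determines $d_2$, and $d_2\le\chi(1)^2\le q^{4n^2}d_2$ because $[G:M^2]\le q^{2n^2}$. By Lemma~\ref{lem:degrees}, the support of $\nu_{\cO'}$ has at most $N'=(2n^2+1)N$ points. Choose $p_0(n)\ge2n$ so that Step~1 applies for all $g\le n^2(2n^2+1)+2N'$. For $p>p_0(n)$, the measures $\nu_\cO$ and $\nu_{\cO'}$ then have the same moments of order at most $2N'$.

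Let $f$ be the monic polynomial whose simple roots are the points of the support of $\nu_{\cO'}$. Then $\int f^2\,d\nu_\cO=0$, so $\nu_\cO$ is supported on these roots. A Vandermonde determinant now gives $\nu_\cO=\nu_{\cO'}$. Summing over $\mathbf c$, we see that the two groups have the same number of irreducible characters of each degree.
\end{proof}

\section{Proof of Theorem~\ref{thm:shadows}}\label{sec:shadows}

The word $W$ and its expression through commutators are familiar from the study of $K_1$ of rings; see Vaserstein~\cite{Vas} and Menal--Moncasi~\cite{MM}. We need a version that respects measures and filtrations.

\begin{lemma}\label{lem:commutator}
Let $i,j\ge1$ and $m=i+j$. Then $\phi_m(A,B)$ is the average of $\tau([u,v])$ over all $u\in M^i$ with image $A$ in $M^i/M^{i+1}$ and all $v\in M^j$ with image $B$ in $M^j/M^{j+1}$.
\end{lemma}

\begin{proof}
For $x\in\pi^i\Lambda$ and $y\in\pi^j\Lambda$, put $u=I+x(I+y)$ and $v=I+yu$. This is a bijection onto $M^i\times M^j$, with inverse $y=(v-I)u^{-1}$, $x=(u-I)(I+y)^{-1}$. Both maps are compatible with reduction modulo every power of $\pi$, so they preserve Haar measure. Also $u\equiv I+x\bmod\pi^{i+1}$ and $v\equiv I+y\bmod\pi^{j+1}$. Finally,
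\[
uvu^{-1}=I+uy=(I+xy)(I+y),\qquad v=(I+yx)(I+y),
\]
so $[u,v]=W(x,y)=W(\pi^jx,\pi^{-j}y)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:shadows}]
Since $W(y,x)=W(x,y)^{-1}$ and $W(cx,y)=W(x,cy)$ for scalars $c$, we have
\begin{equation}\label{eq:symmetry}
\phi_m(B,A)=\overline{\phi_m(A,B)},\qquad \phi_m(cA,B)=\phi_m(A,cB)\quad(c\in\Fq^\times),
\end{equation}
and also $\phi_m(A,0)=\E_B\,\phi_{m+1}(A,B)$ and $\phi_m(0,0)=w_{m+2}$. By Schur's lemma, $\E_{v\in M^1}\tau([u,v])=|\tau(u)|^2$. So Lemma~\ref{lem:commutator} with $j=1$ shows that, for every $l\ge1$,
\begin{equation}\label{eq:support}
\E_B\,\phi_{l+1}(A,B)\ne0\iff A\in\fs_l.
\end{equation}

We next compute $\phi_m$ from Lemma~\ref{lem:commutator} with $i=1$. Realize $\rho$ unitarily on $V$. Give $\mathrm{End}(V)$ the inner product $\langle f,f'\rangle=\tr(ff'^*)/\dim V$, and let $\Ad(u)$ be conjugation by $\rho(u)$. Then $\tau([u,v])=\langle\Ad(u)\rho(v),\rho(v)\rangle$. Let $\mathcal A$ be the span of $\rho(M^m)$. The constituents of $\rho|_{M^m}$ have equal dimensions and equal multiplicities, so Schur orthogonality gives
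\[
\E_{v\in M^m}\langle f,\rho(v)\rangle\,\rho(v)=f/d_m\qquad(f\in\mathcal A).
\]
Let $v_0\in M^{m-1}$ have image $B$. The space $\rho(v_0)\mathcal A$ is stable under $\Ad(M^1)$, because $[M^1,M^{m-1}]\subseteq M^m$. By the last display, $\E_{v\in v_0M^m}\tau([u,v])$ is $d_m^{-1}$ times the trace of $\Ad(u)$ on this space. Let $\mathcal F_B$ be its subspace of $M^2$-invariants, a representation of $M^1/M^2=\fg$. Averaging over a coset of $M^2$, we obtain
\begin{equation}\label{eq:trace}
\phi_m(A,B)=d_m^{-1}\tr(A\mid\mathcal F_B).
\end{equation}

Take $B=0$ first. Since $M^m\subseteq M^2$, the space $\mathcal F_0$ lies in the centre of $\mathcal A$. It has a basis of orthogonal idempotents $e_\omega$, indexed by the $M^2$-orbits $\omega$ in $\Theta_m$. The group $\fg$ permutes them transitively, with some stabilizer $\mathfrak a$. So $\phi_m(A,0)$ equals $[\fg:\mathfrak a]/d_m$ for $A\in\mathfrak a$, and is zero otherwise. By \eqref{eq:support}, $\mathfrak a=\fs_m$, and by \eqref{eq:symmetry} this subgroup is an $\Fq$-subspace. Averaging over $A$ gives $w_{m+1}=1/d_m$. Taking $A=0$ gives $[\fg:\fs_m]/d_m=w_{m+2}=1/d_{m+1}$. This proves (2).

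For general $B$ we have $\mathcal F_B=\bigoplus_\omega\mathcal F_Be_\omega$, and $\fg$ permutes the summands as it permutes the $e_\omega$. Each summand has dimension at most one. Indeed, let $\rho(v_0)a$ and $\rho(v_0)a'$ lie in $\mathcal F_Be_\omega$, with $a\ne0$. Then $a^*a$ and $a^*a'$ are $M^2$-invariant elements of $\mathcal Ae_\omega$, so they are multiples of $e_\omega$. Thus $a^*$ is a non-zero multiple of the inverse of $a$ in $\mathcal Ae_\omega$, and $a'\in\mathbb Ca$.

Consequently $\mathcal F_B$ is either zero or induced from a linear character of $\fs_m$. By \eqref{eq:trace} and \eqref{eq:symmetry}, it is zero exactly when $\phi_m(B,0)=0$, that is, when $B\notin\fs_m$. So $\phi_m$ vanishes off $\fs_m\times\fs_m$. On $\fs_m\times\fs_m$, the function $\Omega=d_{m+1}\phi_m$ is a character in the first variable, and by \eqref{eq:symmetry} also in the second. Define $\beta_m(A,B)\in\Fq$ by
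\[
\bar\psi(c\,\beta_m(A,B))=\Omega(cA,B)\quad\text{for all }c\in\Fq.
\]
By \eqref{eq:symmetry}, $\beta_m$ is $\Fq$-bilinear. Its radical is the set of $A$ with $\E_B\,\phi_m(A,B)\ne0$, which is $\fs_{m-1}$ by \eqref{eq:support}.

Finally, let $f$ be a polynomial over $\cO$. Apply \eqref{eq:shift} to $\pi^mx$, with $z=f(x)$. This gives $\phi_m(A,f(A))=\phi_m(A,0)$. So for $A\in\fs_m$ we have $f(A)\in\fs_m$ and $\Omega(A,f(A))=1$. This completes (1). Taking $f(A)=cA$ for all $c$ shows that $\beta_m(A,A)=0$, which completes (3).
\end{proof}

\section{Proof of Proposition~\ref{prop:lie}}\label{sec:lie}

We begin with a variant of Mantel's bound for triangle-free graphs.

\begin{lemma}\label{lem:poset}
If a poset with $m\ge3$ elements has $N$ comparable pairs and $E$ covering pairs, then $m^2-N\ge\frac52E+1$.
\end{lemma}

\begin{proof}
We may assume $E>0$. By the Cauchy--Schwarz inequality, some covering pair $x<y$ has degree sum $\sigma\ge4E/m$ in the Hasse diagram. The diagram has no triangles, so $x$ and $y$ have no common neighbour. Hence $\sigma\le m$ and $E\le\lfloor m^2/4\rfloor$. Let $a_1,a_2,a_3,a_4$ count the elements covered by $x$, covering $x$, covered by $y$, and covering $y$. These four sets are disjoint antichains, and $\sum a_i=\sigma$. So $N\le\binom m2-\sum\binom{a_i}2$, that is,
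\[
m^2-N\ge\tfrac12\Bigl(m^2+m-\sigma+\sum a_i^2\Bigr).
\]
If $\sigma<m$, then $\sum a_i^2\ge\sigma^2/4$ shows that the right side is at least
\[
\tfrac58m\sigma+\tfrac12+\tfrac18(m-\sigma)(4m-\sigma)\ge\tfrac52E+1.
\]
Let $\sigma=m$, so that the neighbourhoods of $x$ and $y$ form a bipartition of the diagram. No element covered by $x$ is adjacent to an element covering $y$. So if $a_1a_4\ne0$, then $E\le m^2/4-1$, while $m^2-N\ge\frac58m^2$. If $a_1a_4=0$, then $\sum a_i^2\ge m^2/3$, and $m^2-N\ge\lceil\frac23m^2\rceil\ge\frac52\lfloor m^2/4\rfloor+1$. The last step is an equality for $m=3,4$, and follows from $m^2/24\ge1$ for $m\ge5$.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{prop:lie}]
We may assume that the field is algebraically closed. Choose a diagonal cocharacter whose weights on the matrix units $E_{ij}$, $i\ne j$, are distinct and non-zero. Replace $\fs$ by its limit under this cocharacter. The limit is a subalgebra with the same $c$, and $h$ does not decrease. So we may assume that $\fs$ is spanned by a space $\mathfrak t$ of diagonal matrices and some of the $E_{ij}$. Then $[\fs,\fs]$ has the same form.

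For $i\ne j$, draw an arrow $i\to j$ if $E_{ij}\in\fs$, and call it \emph{free} if $E_{ij}\notin[\fs,\fs]$. Thus $h+1$ is the number of free arrows plus $\dim\mathfrak t/(\mathfrak t\cap[\fs,\fs])$. We note three facts.
\begin{itemize}
\item If $i\to l\to j$ and $i\ne j$, then there is an arrow $i\to j$, and it is not free.
\item If $i\to j$ is free, then $t_{ii}=t_{jj}$ for all $t\in\mathfrak t$.
\item If there is a double arrow $i\rightleftarrows j$, then $E_{ii}-E_{jj}\in[\fs,\fs]$. So no arrow between $i$ and a third index is free.
\end{itemize}
Call the connected components of the graph of free arrows and double arrows \emph{blocks}. By the facts above, there are two kinds.

A block of the first kind has no double arrow. Every $t\in\mathfrak t$ is scalar on it, its arrows define a partial order, and its free arrows are covering pairs. A block of the second kind is connected by double arrows. Then $[\fs,\fs]$ contains all diagonal matrices of trace zero supported on it. It has no free arrow, unless it has size two, the characteristic is two and $\mathfrak t$ is scalar on it. In that case it has at most two free arrows, and $\mathfrak t$ has trace zero on it. An element of $\mathfrak t$ is determined modulo $[\fs,\fs]$ by its values on the blocks of the first kind and its traces on those of the second kind.

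For a block $b$ of size $n_b$, let $h_b$ be its number of free arrows, except that $h_b=1$ if $n_b=2$ and $b$ has any free arrow. Let $c_b$ be the codimension in $\mathfrak{gl}_{n_b}$ of the projection of $\fs$ to the block. There is at most one arrow between two indices in different blocks. Therefore
\[
h+1\le\sum_b(1+h_b),\qquad c\ge\sum_bc_b+\sum_{b<b'}n_bn_{b'}.
\]
If $n_b\ge3$, then $c_b\ge\frac52h_b$. This is trivial for the second kind. For the first kind it follows from Lemma~\ref{lem:poset}, since $c_b\ge n_b^2-1-N$.

Suppose that some block $b_0$ has size at least three. Every other block satisfies $c_b+3n_b\ge\frac52(1+h_b)$. Adding these inequalities to $c_{b_0}\ge\frac52h_{b_0}$ gives $c\ge\frac52h$.

Suppose instead that all blocks have size at most two, and let $u$ be the number of blocks of size two with no free arrow. A block of size two with a free arrow has $c_b\ge1$. Hence $h\le n-1-u$ and $c\ge\binom n2-u$. In particular $h\le n-1$, and $5h\le2c$ if $n\ge5$.
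\end{proof}

\end{document}
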